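# The cost of exact linear constraints in model-based gene-set analysis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wang, He, Larget and Newton showed that the activation hypothesis of the role model is equivalent to a system of linear inequalities in binary variables. We determine what it takes to drop the requirement that the variables be binary. After one of their inequalities is strengthened, the system describes the convex hull of the admissible states if and only if every node on a cycle of the incidence graph has a neighbor of degree one. In general no small system does so, even with auxiliary variables. For collections with $N$ genes and sets in total, the worst case requires $2^{\Theta(N)}$ inequalities. This holds already for sets of two genes with each gene in three sets, and these sizes cannot be lowered. For every bounded-degree pattern of overlaps, the worst-case cost of approximating the maximal log posterior to a fixed tolerance is exponential in the treewidth of the pattern. The lower bounds come from an estimate of nonnegative rank that also improves the $2^{\Omega(n/\log n)}$ bound of Göös, Jain and Watson for stable set polytopes to the $2^{\Omega(n)}$ that they conjectured.

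## 1. Introduction

Model-based gene-set analysis explains an experimental gene list by activating some of the sets in a collection such as Gene Ontology (GO) [Bauer, Gagneur and Robinson (2010)]. Because the sets overlap, different patterns of activity may explain the list in exactly the same way. The activation hypothesis removes this ambiguity by requiring that a set be active precisely when all of its genes are active [Newton, He and Kendziorski (2012)].

Our starting point is Theorem 2.2 of Wang et al. (2015), which expresses the hypothesis through three families of linear inequalities. The log posterior is linear in the same variables, so its mode can be found by integer programming. The inequalities characterize the hypothesis only among binary vectors, however, and it is this restriction that makes the computation expensive. We ask when it can be removed, and how many inequalities are needed to remove it.

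We answer both questions. First, we strengthen the third family and identify exactly the collections for which the resulting system describes the convex hull of the admissible states. Second, we find the worst-case size of an exact description, up to a constant factor in the exponent, under every restriction on the sizes of sets and the number of sets per gene. Third, we show that this cost persists when only the maximal log posterior is wanted, and only approximately.

The lower bounds belong to the theory of extended formulations [Yannakakis (1991)]. Polytopes with binary vertices in dimension $n$ that need $2^{\Omega(n)}$ inequalities exist by counting [Rothvoss (2013)]. For explicit polytopes, Fiorini et al. (2015) obtained $2^{\Omega(\sqrt n)}$. Göös, Jain and Watson (2018) obtained $2^{\Omega(n/\log n)}$ for stable sets in graphs of bounded degree, and Schade, Sinha and Weltge (2025) extended that bound to approximate descriptions. Combined with our reductions, these results would leave a logarithmic gap in the exponent. Göös, Jain and Watson conjectured that the logarithm can be removed, and our main technical result removes it.

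Two very recent papers are related. Part (2026) proves a $2^{\Omega(n)}$ bound for the nonnegative tensor rank of a similar parity problem, which does not bound the matrix rank needed here. Kothari and Lin (2026) give exponential bounds for semidefinite relaxations of constraint satisfaction problems. We have not determined whether their method also yields our Corollary 4.3, and we use nothing from either paper.

## 2. Role model

### 2.1. Model

A *system* consists of finitely many *parts* $p$ (genes) and *wholes* $w$ (gene sets). Each whole is a nonempty set of parts, and each part lies in some whole. The bipartite incidence graph $\mathcal G$ joins $p$ to $w$ when $p\in w$. We write $N$ for its number of nodes.

Wholes and parts carry binary activities $Z_w$ and $A_p$. A state $(Z,A)$ satisfies the *activation hypothesis* (AH) if
$$
A_p=\max_{w:\,p\in w}Z_w\quad\text{for all }p,\qquad Z_w=\min_{p:\,p\in w}A_p\quad\text{for all }w. \tag{2.1}
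$$
Given the activities, parts enter the gene list $x=(x_p)$ independently, with probability $\gamma$ if active and $\alpha$ if inactive, where $0<\alpha<\gamma<1$. The prior makes the $Z_w$ independent Bernoulli$(\pi)$, with $0<\pi<1$, and then conditions on AH. Up to a term not involving the state, the log posterior is
$$
l_x(Z,A)=c_1\sum_w Z_w+c_2\sum_{p:\,x_p=0}A_p+c_3\sum_{p:\,x_p=1}A_p, \tag{2.2}
$$
where
$$
c_1=\log\frac{\pi}{1-\pi},\qquad c_2=\log\frac{1-\gamma}{1-\alpha}<0,\qquad c_3=\log\frac{\gamma}{\alpha}>0 .
$$
Logarithms are natural throughout.

### 2.2. Activation hypothesis

Let $\mathcal P$ be the convex hull of the states satisfying AH. Wang et al. (2015) proved that these states are the binary solutions of

1. $Z_w\le A_p$ whenever $p\in w$;
2. $A_p\le\sum_{w:\,p\in w}Z_w$ for all $p$;
3. $\sum_{p\in w}(Z_w-2A_p+2)\ge1$ for all $w$.

Let $\mathcal L_0$ be the set of solutions with coordinates in $[0,1]$. Let $\mathcal L$ be the corresponding set when the third family is replaced by the usual linearization of a product of binaries,
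$$
Z_w+\sum_{p\in w}(1-A_p)\ge1\quad\text{for all }w. \tag{2.3}
$$
Then $\mathcal P\subseteq\mathcal L\subseteq\mathcal L_0$.

Call a part *private* if it lies in only one whole. Call a node of $\mathcal G$ *anchored* if it has a neighbor of degree one. Thus a whole is anchored if it has a private part, and a part is anchored if it forms a whole by itself. We prove the following in Section 5.

**Theorem 2.1.** *For every system:*

1. *The binary points of $\mathcal L$ are the states satisfying AH.*
2. *$\mathcal L=\mathcal P$ if and only if every node that lies on a cycle of $\mathcal G$ is anchored.*
3. *$\mathcal L_0=\mathcal L$ if and only if every whole has a private part. This happens if and only if AH excludes no vector $Z$.*

The original system therefore has fractional vertices whenever AH restricts $Z$ at all. The condition in the second statement can be checked in linear time by finding the bridges of $\mathcal G$. When it holds, one linear program gives the posterior mode.

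The proof identifies the AH states with the maximal stable sets of $\mathcal G$. Their polytope was described by Farber (1984) for a class of graphs that includes forests, and by Mahjoub and Mailfert (2006) for cycles. In the special case that every part is anchored, the second statement reduces to the Berge-acyclicity criterion of Del Pia and Khajavirad (2018) and Buchheim, Crama and Rodríguez-Heck (2019).

## 3. Size of exact descriptions

When the condition of Theorem 2.1 fails, one might add inequalities or variables. A *description* of a polyhedron is a system of linear equations and inequalities, in any number of variables, whose solution set is mapped onto the polyhedron by an affine map. Its *size* is the number of inequalities. The *extension complexity* $\operatorname{xc}(\mathcal P)$ is the least size of a description of $\mathcal P$.

Let $X_{s,m}(N)$ be the largest value of $\operatorname{xc}(\mathcal P)$ among systems with at most $N$ nodes in which every whole has at most $s$ parts and every part lies in at most $m$ wholes.

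**Theorem 3.1.** *If $s=1$, or $m=1$, or $s=m=2$, then $X_{s,m}(N)=O(N)$. In every other case,*
$$
2^{cN}\le X_{s,m}(N)\le 2^{N/2}\qquad\text{for all }N\ge N_0,
$$
*where $c>0$ and $N_0$ are absolute constants.*

The upper bound comes from listing the states. Up to the constant in the exponent, then, no linear description improves on enumeration in the worst case, even for very sparse collections.

## 4. Decoding functional signals via linear programming

### 4.1. MAP via LP

Maximum a posteriori (MAP) estimation involves only the objectives (2.2), so it might need less than an exact description. Fix $\alpha,\gamma,\pi$ and a tolerance $\varepsilon\ge0$. Call a polyhedron $\mathcal Q\supseteq\mathcal P$ *$\varepsilon$-accurate* if
$$
\sup_{\mathcal Q}l_x\le\max_{\mathcal P}l_x+\varepsilon\qquad\text{for every gene list }x.
$$
It may depend on the system and the parameters, but not on $x$.

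One might also hope that particular arrangements of overlaps are easy. Given a graph $G$, say that a system has *pattern* $G$ if its wholes are divided into groups, one for each node of $G$, so that overlapping wholes lie in the same group or in adjacent groups. The next theorem shows that, among patterns of bounded degree, treewidth alone decides the matter.

**Theorem 4.1.**

1. *Fix $d$, $\alpha,\gamma,\pi$ and $\varepsilon$. There is a constant $D$ with the following property. For every connected graph $G$ with maximum degree at most $d$ and treewidth $t\ge11$, there is a system with pattern $G$ in which groups have at most $4^d$ wholes, wholes have at most $D$ parts, and parts lie in at most two wholes, and for which every description of an $\varepsilon$-accurate polyhedron has size at least $e^{t/4800}-1$.*
2. *If a system has a pattern of treewidth $t$, with at most $q$ wholes per group and $D$ parts per whole, then $\operatorname{xc}(\mathcal P)=O(2^{q(D+1)(t+1)}N)$.*

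The second statement applies a known upper bound and is included to show that the first has the right order. For cubic expanders, $t$ is proportional to $N$.

### 4.2. A parity matrix

Both lower bounds come from one matrix. Let $G=(V,E)$ be a connected graph, and fix a set $O\subseteq V$ of odd size. Define $g:\mathbb Z_4\times\mathbb Z_4\to\{0,1\}$ by
$$
g(u,u')=\begin{cases}0,&u-u'\in\{0,1\},\\ 1,&u-u'\in\{2,3\}.\end{cases}
$$
For $a,b\in\mathbb Z_4^E$, call a node $v$ *violated* if
$$
\sum_{e\ni v}g(a_e,b_e)\not\equiv\mathbf 1[v\in O]\pmod 2 .
$$
Summing over $v$ shows that the number $\operatorname{viol}(a,b)$ of violated nodes is odd. Hence, for $\theta\ge0$, the matrix
$$
M_\theta(a,b)=\operatorname{viol}(a,b)-1+\theta
$$
is nonnegative. Its *nonnegative rank* $\operatorname{rk}_+(M_\theta)$ is the least number of nonnegative rank-one matrices that sum to it.

**Theorem 4.2.** *Suppose that $U\subseteq V$ has $k\ge12$ nodes, that $\eta>0$, and that at least $\eta\min\{|U\cap B|,|U\setminus B|\}$ edges leave each set $B\subseteq V$. Then, for $0\le\theta<1$,*
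$$
\operatorname{rk}_+(M_\theta)\ge\exp\{(1-\theta)\eta k/2400\}.
$$
*In particular, $\operatorname{rk}_+(M_\theta)\ge\exp\{(1-\theta)t/2400\}$ for every connected graph of treewidth $t\ge11$.*

The range of $\theta$ is best possible, since $\operatorname{rk}_+(M_1)\le\sum_v4^{\deg v}$. Write $\operatorname{STAB}(\Lambda)$ for the convex hull of the indicators of the stable sets of a graph $\Lambda$.

**Corollary 4.3.** *There are explicit $207$-regular graphs $\Lambda$, with arbitrarily large numbers $n$ of nodes, for which $\operatorname{xc}(\operatorname{STAB}(\Lambda))=2^{\Omega(n)}$.*

The matrix and the reduction to stable sets are those of Göös, Jain and Watson (2018), with the smaller function $g$ of Göös and Pitassi (2018). Up to relabeling, this $g$ is a restriction of the function they use, so Theorem 4.2 also applies to their own graphs built on expanders.

We borrow from them the idea of comparing inputs with different numbers of violations, which is related to the method of Rothvoss (2017). The use of entropy and of a cut-and-paste identity for Hellinger distance follows Bar-Yossef et al. (2004). Andoni, Jayram and Pătraşcu (2010) combined such distances with Poincaré inequalities in another setting.

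The earlier proof creates violations along edge-disjoint paths, and the length of these paths costs a factor $\log n$. We avoid paths altogether. After averaging over the cycles of $G$, the squared Hellinger distance associated with a pair of nodes becomes a nonnegative combination of cuts, to which expansion applies without loss. An inequality on five nodes then completes the argument.

### 4.3. Other issues

Our lower bounds concern the worst case, and their constants are small. They do not predict running times on GO. They also do not cover reductions that depend on the gene list, such as the shrinking step of Wang et al. (2015).

Aboulker et al. (2019) conjecture that the correlation polytope of every graph has extension complexity exponential in the treewidth. Theorem 4.1 is a counterpart in which degrees are bounded and each node carries a bounded group of binary variables. It does not settle their conjecture.

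## 5. Proofs

### 5.1. Proof of Theorem 2.1

Put $Y_w=Z_w$ and $Y_p=1-A_p$. Condition (2.1) says that a node has $Y_v=1$ exactly when none of its neighbors does. So the AH states are the indicators of the maximal stable sets of $\mathcal G$. In these variables $\mathcal L$ is given by $Y\ge0$ and
$$
Y_u+Y_v\le1\quad(u\sim v),\qquad Y_v+\sum_{u\sim v}Y_u\ge1\quad(\text{all }v). \tag{5.1}
$$
The binary solutions are again the maximal stable sets. This proves the first statement.

*Sufficiency in the second statement.* Suppose that no cycle passes through an unanchored node, and let $Y\in\mathcal L$. We construct a random maximal stable set that contains each node $v$ with probability $Y_v$.

Delete all edges at unanchored nodes, and call the remaining components *pieces*. The deleted edges are bridges, so they link the pieces in a forest. Each piece $B$ is either a set of anchored nodes or a single unanchored node. Let $B^+$ consist of $B$ and its neighbors. We first define a random stable subset of $B^+$ with marginals $Y$.

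If $B$ consists of anchored nodes, draw $\zeta$ uniformly from $(0,1)$. Choose the wholes with $\zeta<Y_w$ and the parts with $\zeta>1-Y_p$. By (5.1), no two adjacent nodes are chosen.

If $B=\{v\}$ is unanchored, choose $v$ alone with probability $Y_v$. Otherwise, lay arcs of lengths $Y_u/(1-Y_v)$, for $u\sim v$, end to end around a circle of circumference one. Choose the neighbors whose arcs contain a uniform random point. By (5.1), each arc has length at most one and the arcs cover the circle. So the marginals are correct, and $v$ or one of its neighbors is always chosen.

Now root each tree of pieces and work outward. When we reach a piece $B$ through a bridge $uv$, the only nodes of $B^+$ already decided are $u$ and $v$. Their joint law is determined by $Y_u$ and $Y_v$, because they are never both chosen. We may therefore sample the rest of $B^+$ conditionally on this pair, and every $B^+$ receives its prescribed law.

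The resulting set is stable, and it contains each unanchored node or one of its neighbors. If $v$ is anchored by a neighbor $u$ of degree one, then (5.1) gives $Y_u+Y_v=1$, so exactly one of the two is chosen almost surely. The set is therefore maximal, and $Y\in\mathcal P$.

*Necessity.* Let $v$ be an unanchored node on a cycle. Some component $C$ of $\mathcal G-v$ contains $r\ge2$ neighbors of $v$. Put $Y_v=0$, and define the other coordinates as follows.

| | on the side of $v$ | on the opposite side |
|---|---|---|
| in $C$ | $1-1/r$ | $1/r$ |
| outside $C$ | $1$ | $0$ |

The two values on each edge of $\mathcal G-v$ sum to one. Every node other than $v$ lies on such an edge, because $v$ is unanchored. The values at the neighbors of $v$ also sum to one. Thus $Y\in\mathcal L$.

Suppose that $Y$ were an average of AH states. Each of these states would be tight in every constraint that is tight at $Y$. Tightness on the edges of $C$ makes the $r$ neighbors of $v$ in $C$ equal. The state also vanishes at $v$ and at its other neighbors. Tightness at $v$ then makes $r$ equal binary numbers sum to one, which is impossible.

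*The third statement.* If $w$ has a private part $p$, the first two families give $Z_w=A_p$, which implies (2.3) for $w$. So $\mathcal L_0=\mathcal L$ when every whole has a private part. In that case every $Z$ satisfies AH, since an inactive whole has an inactive private part.

Suppose instead that $w$ has no private part. Activating all wholes except $w$ violates AH. If $|w|\ge2$, set $Z_w=1/|w|$ and all other coordinates of $(Z,A)$ to $1$. If $|w|=1$, set $Z_w=0$ and all other coordinates to $1/2$. In either case the point lies in $\mathcal L_0$ and violates (2.3). ∎

### 5.2. Two lemmas

Give $\Gamma=\mathbb Z_8^E$ the uniform distribution, and let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to it. Write $1_e$ for the unit vector at $e$, and let $\xi$ be uniform on $\{0,1\}^E$. For $F:\Gamma\to[0,\infty)$, define
$$
KF(j)=\mathbb E\,F(j+\xi),\qquad \nabla_e(F)=\big\|\sqrt F-\sqrt{F(\cdot+4\cdot1_e)}\big\|^2 .
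$$
The functional $\nabla_e$ is unchanged when $F$ is translated. It is also convex, because $(u,v)\mapsto(\sqrt u-\sqrt v)^2$ is convex.

**Lemma 5.1.** *If $F_1,\dots,F_R\ge0$ sum to a constant $m>0$, then*
$$
\sum_{i=1}^R\sum_{e\in E}\nabla_e(KF_i)\le64\,m\log R .
$$

*Proof.* Write $\operatorname{Ent}(F)=\mathbb E F\log F-\mathbb EF\log\mathbb EF$. We use two standard facts.

First, for a nonnegative function $f$ of $\xi$, subadditivity of Shannon entropy gives
$$
\sum_e\operatorname{Ent}(\mathbb E[f\mid\xi_e])\le\operatorname{Ent}(f).
$$
Second, if a function takes the values $u$ and $v$ with probability $1/2$ each, Pinsker's inequality shows that its entropy is at least
$$
\frac{(u-v)^2}{4(u+v)}\ge\frac{(\sqrt u-\sqrt v)^2}{4}.
$$

Fix $F\ge0$, and let $F^e(j)=\mathbb E[F(j+\xi)\mid\xi_e=0]$. Apply both facts to $f(\xi)=F(j+\xi)$ and average over $j$. This gives
$$
\sum_e\big\|\sqrt{F^e}-\sqrt{F^e(\cdot+1_e)}\big\|^2\le4\,\mathbb E\,[F\log F-KF\log KF]\le4\operatorname{Ent}(F),
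$$
where the last step is Jensen's inequality.

By the triangle inequality over four unit steps, $\nabla_e(F^e)$ is at most $16$ times the term for $e$ on the left. Since $KF$ is the average of $F^e$ and a translate of $F^e$, we have $\nabla_e(KF)\le\nabla_e(F^e)$. Hence $\sum_e\nabla_e(KF)\le64\operatorname{Ent}(F)$.

Finally, put $m_i=\mathbb EF_i$. Since $F_i\le m$ and $\sum_i m_i=m$,
$$
\sum_i\operatorname{Ent}(F_i)\le\sum_im_i\log(m/m_i)\le m\log R .\qquad∎
$$

In what follows, the sum of two sets is their symmetric difference.

**Lemma 5.2.** *Let $h$ be a nonnegative function on the even subsets of a five-element set $T$. For $r=0,2,4$, let $\Psi_r$ be the average of $h(\sigma)h(\sigma+Q)$ over all even $\sigma\subseteq T$ and all $Q\subseteq T$ of size $r$. Then*
$$
50\Psi_2\le23\Psi_0+35\Psi_4 .
$$

*Proof.* Put $\chi_v(\sigma)=(-1)^{\mathbf 1[v\in\sigma]}$. The five signs have product one, and any four of them are independent and uniform. The sixteen characters of the group of even subsets are $1$, $\chi_v$ and $\chi_u\chi_v$. So we may write
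$$
h=h_0+\sum_vh_v\chi_v+\sum_{u<v}h_{uv}\chi_u\chi_v .
$$
Let $W_0=h_0^2$, $W_1=\sum h_v^2$ and $W_2=\sum h_{uv}^2$. Averaging the characters over the sets $Q$ of each size gives
$$
\Psi_0=W_0+W_1+W_2,\qquad\Psi_2=W_0+\tfrac15W_1-\tfrac15W_2,\qquad\Psi_4=W_0-\tfrac35W_1+\tfrac15W_2 .
$$
Thus $23\Psi_0+35\Psi_4-50\Psi_2=8(W_0-W_1+5W_2)$, and we must show that $W_1\le W_0+5W_2$.

Number the elements so that $|h_1|\ge\dots\ge|h_5|$. Put $s=|h_2|+|h_3|$ and $\rho=\sqrt{W_2}$. Then $|h_1|\ge s/2$, and
$$
W_1\le h_1^2+h_2^2+3h_3^2\le h_1^2+s^2 .
$$

Average the inequality $h\ge0$ with $\chi_1$ fixed so that $h_1\chi_1=-|h_1|$. This gives $h_0\ge|h_1|$. Next average it with $\chi_1,\chi_2,\chi_3$ all fixed in this way. The only pair terms that survive are $12$, $13$, $23$ and $45$, and their coefficients have total absolute value at most $2\rho$. This gives $h_0\ge|h_1|+s-2\rho$.

If $s\le2\rho$, the first bound yields $W_1\le W_0+4W_2$. Otherwise the second bound yields
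$$
W_0\ge h_1^2+s(s-2\rho)+(s-2\rho)^2=h_1^2+s^2+(s-3\rho)^2-5\rho^2\ge W_1-5W_2 .\qquad∎
$$

### 5.3. Proof of Theorem 4.2

Suppose that $M_\theta(a,b)=\sum_{i=1}^R\mu_i(a)\nu_i(b)$ with all $\mu_i,\nu_i\ge0$.

For $z\in\mathbb F_2^E$, let $\partial z$ be the set of nodes $v$ for which $\sum_{e\ni v}z_e$ is odd. Since $G$ is connected, $\partial$ maps onto the even subsets of $V$. Let $\mathcal C$ be its kernel. If $g(a_e,b_e)=z_e$ for all $e$, then the set of violated nodes is $\partial z+O$.

*Step 1: Smoothing preserves products.* For $j\in\Gamma$, define $a(j),b(j)\in\mathbb Z_4^E$ by
$$
a(j)_e=\lceil j_e/2\rceil,\qquad b(j)_e=\lfloor j_e/2\rfloor .
$$
Then $g\big(a(j)_e,\,b(j+4z)_e\big)=z_e$. Consequently the functions
$$
F_{i,z}(j)=\mu_i(a(j))\,\nu_i(b(j+4z))
$$
satisfy, for every $j$,
$$
\sum_iF_{i,z}(j)=|\partial z+O|-1+\theta. \tag{5.2}
$$

For fixed $j$, the vector $a(j+\xi)$ depends only on the $\xi_e$ with $j_e$ even. The vector $b(j+4z+\xi)$ depends only on the $\xi_e$ with $j_e$ odd. The two are therefore independent. With $\bar\mu_i=K(\mu_i\circ a)$ and $\bar\nu_i=K(\nu_i\circ b)$, we obtain
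$$
KF_{i,z}(j)=\bar\mu_i(j)\,\bar\nu_i(j+4z). \tag{5.3}
$$

*Step 2: Averaging over cycles.* Call a function on $\Gamma$ *invariant* if it is unchanged by $j\mapsto j+4y$ for all $y\in\mathcal C$. For an invariant $H$ and an even set $Q\subseteq V$, define
$$
\tau_QH(j)=H(j+4z),\qquad\text{where }\partial z=Q .
$$
The choice of $z$ does not matter. The maps $\tau_Q$ preserve norms and satisfy $\tau_Q\tau_{Q'}=\tau_{Q+Q'}$.

Let $\mu_i^*(j)$ and $\nu_i^*(j)$ be the averages of $\bar\mu_i(j+4y)$ and $\bar\nu_i(j+4y)$ over $y\in\mathcal C$. For an odd set $S\subseteq V$, define the invariant function
$$
H_{i,S}=\big(\mu_i^*\cdot\tau_{S+O}\,\nu_i^*\big)^{1/2}.
$$
Let $y$ be uniform on $\mathcal C$, and independently let $z$ be uniform subject to $\partial z=S+O$. Then $y+z$ has the law of $z$ and is independent of $y$. So (5.3) gives
$$
H_{i,S}(j)^2=\mathbb E_{y,z}\,KF_{i,z}(j+4y). \tag{5.4}
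$$
By (5.2),
$$
\sum_i\|H_{i,S}\|^2=|S|-1+\theta. \tag{5.5}
$$

For even $Q$, put
$$
\Delta_S(Q)=\sum_i\|H_{i,S}-\tau_QH_{i,S}\|^2 .
$$
Regarding an edge $e$ as a pair of nodes, we have $\Delta_S(e)=\sum_i\nabla_e(H_{i,S}^2)$. When $|S|=3$, equation (5.4), convexity and Lemma 5.1 give
$$
\sum_{e\in E}\Delta_S(e)\le\mathbb E_z\sum_i\sum_e\nabla_e(KF_{i,z})\le64(2+\theta)\log R\le192\log R. \tag{5.6}
$$

*Step 3: From edges to all pairs.* Fix $i$, $S$ and $j$, and consider $\sigma\mapsto\tau_\sigma H_{i,S}(j)$ as a function on the even subsets of $V$. Expand it in the characters $(-1)^{|B\cap\sigma|}$, where $B$ ranges over the subsets of $V$ that omit one fixed node. Apply Parseval's identity, average over $j$, and sum over $i$. The result is
$$
\Delta_S(Q)=\sum_B\lambda_B\,\mathbf 1\big[\,|B\cap Q|\text{ is odd}\,\big],
$$
with coefficients $\lambda_B\ge0$ that do not depend on $Q$.

A set $B$ separates $|U\cap B|\,|U\setminus B|$ pairs of nodes in $U$. By hypothesis, this number is at most $k/\eta$ times the number of edges that $B$ separates. For $|S|=3$, therefore, (5.6) gives
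$$
\sum_{Q\subseteq U,\ |Q|=2}\Delta_S(Q)\le\frac k\eta\sum_{e\in E}\Delta_S(e)\le\frac{192\,k\log R}{\eta}.
$$
Let $\delta$ be the average of $\Delta_S(Q)/2$ over all disjoint $S,Q\subseteq U$ with $|S|=3$ and $|Q|=2$. Since $\binom{k-3}{2}\ge k^2/4$ for $k\ge12$,
$$
\delta\le\frac{384\log R}{\eta k}. \tag{5.7}
$$

*Step 4: Five nodes.* Let $T\subseteq U$ have five nodes, let $Q\subseteq T$ be even, and put $S=T\setminus Q=T+Q$. Then
$$
H_{i,T}\cdot\tau_QH_{i,T}=H_{i,S}\cdot\tau_QH_{i,S},
$$
because both sides equal the square root of $\mu_i^*\cdot\tau_Q\mu_i^*\cdot\tau_{T+O}\nu_i^*\cdot\tau_{S+O}\nu_i^*$. Together with (5.5), this gives
$$
\sum_i\langle H_{i,T},\tau_QH_{i,T}\rangle=|S|-1+\theta-\tfrac12\Delta_S(Q). \tag{5.8}
$$

Apply Lemma 5.2 to $h(\sigma)=\tau_\sigma H_{i,T}(j)$, for even $\sigma\subseteq T$. Average over $j$ and $T$, and sum over $i$. By (5.8), the quantities that replace $\Psi_0$, $\Psi_2$ and $\Psi_4$ are, respectively, $4+\theta$, $2+\theta-\delta$, and a number that is at most $\theta$. Hence
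$$
50(2+\theta-\delta)\le23(4+\theta)+35\theta ,
$$
that is, $\delta\ge4(1-\theta)/25$. With (5.7), we conclude that $\log R\ge(1-\theta)\eta k/2400$.

*Treewidth.* A graph of treewidth $t$ has a set $U$ of at least $t+1$ nodes in which any two subsets of the same size $r$ are joined by $r$ node-disjoint paths [Reed (1997); see also Harvey and Wood (2017)]. Choose such subsets inside $U\cap B$ and $U\setminus B$, with $r$ as large as possible. Each path uses an edge leaving $B$, so the hypothesis holds with $\eta=1$. ∎

### 5.4. Proof of Corollary 4.3

We use the following observation of Yannakakis (1991). Suppose that a polyhedron has a description of size $R$, that the affine functions $f_a$ are nonnegative on it, and that it contains the points $u_b$. Then
$$
\operatorname{rk}_+\big(f_a(u_b)\big)_{a,b}\le R+1. \tag{5.9}
$$
Indeed, by Farkas' lemma, each $f_a$ agrees on the solution set with a nonnegative combination of the constant $1$ and the slacks of the $R$ inequalities.

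For a connected graph $G$ with $n\ge2$ nodes, define a graph $\Lambda(G)$ as follows. Its nodes are the pairs $(v,\phi)$, where $v\in V$ and $\phi$ assigns an element of $\mathbb Z_4$ to each edge at $v$. Two pairs are adjacent if they assign different values to some edge.

A stable set contains at most one pair for each $v$. The stable sets of size $n$ are the sets $J_b$ formed by the restrictions of a single $b\in\mathbb Z_4^E$. For $a\in\mathbb Z_4^E$, let
$$
\Sigma_a=\Big\{(v,\phi):\ \sum_{e\ni v}g(a_e,\phi_e)\equiv\mathbf 1[v\in O]\pmod2\Big\}.
$$
Then
$$
|J_b\cap\Sigma_a|=n-\operatorname{viol}(a,b),\qquad |J\cap\Sigma_a|\le n-1\ \text{ for every stable set }J. \tag{5.10}
$$
Apply (5.9) to the functions $n-1-|J\cap\Sigma_a|$, which are affine in the indicator of $J$, and to the points $J_b$. This gives
$$
\operatorname{xc}(\operatorname{STAB}(\Lambda(G)))\ge\operatorname{rk}_+(M_0)-1 .
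$$

There is an $\eta>0$ such that, for every large even $n$, some cubic graph on $n$ nodes satisfies the hypothesis of Theorem 4.2 with $U=V$ [Bollobás (1988)]. Such graphs can be constructed explicitly [Alon (2021)]. For these graphs, $\Lambda(G)$ has $64n$ nodes, each of degree $63+3\cdot48=207$, and
$$
\operatorname{xc}(\operatorname{STAB}(\Lambda(G)))\ge e^{\eta n/2400}-1. \tag{5.11}
$$
∎

### 5.5. Proof of Theorem 3.1

*Upper bounds.* Under AH, each of $Z$ and $A$ determines the other. One of them has at most $N/2$ coordinates, so there are at most $2^{N/2}$ states. Using one nonnegative weight for each state gives $\operatorname{xc}(\mathcal P)\le2^{N/2}$.

If $s=1$, $m=1$ or $s=m=2$, every component of $\mathcal G$ is a star, a path or a cycle. The polytope $\mathcal P$ is the product of the polytopes of the components. For stars and paths, Theorem 2.1 gives a description of linear size.

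The maximal stable sets of a cycle are the cyclic binary words that contain neither $11$ nor $000$. These words correspond to the source-to-sink paths in a layered acyclic network that records the first two letters and the latest two. The network has linear size, and its unit flows give the required description.

*Lower bound.* Let $\Lambda$ be the graph in (5.11). Replace each of its nodes by a cycle of $207$ parts, and make each edge of this cycle a whole with two parts. For each edge of $\Lambda$, add a *cross* whole containing one part from each of the two corresponding cycles, using every part exactly once in this way. Each whole now has two parts, each part lies in three wholes, and $\mathcal G$ has $33120\,n$ nodes.

Consider the face of $\mathcal P$ on which $Z_w=0$ for every cross whole, and $Z_w=A_p=A_{p'}$ for every cycle whole $w=\{p,p'\}$. In a state on this face, $A$ is constant on each cycle. By (2.1), the active cycles form a stable set of $\Lambda$. Conversely, every stable set gives such a state. So the face projects onto $\operatorname{STAB}(\Lambda)$.

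Passing to a face or a projection cannot increase extension complexity. Taking $n$ as large as $N$ permits, (5.11) gives the lower bound for $(s,m)=(2,3)$.

Interchanging the two sides of $\mathcal G$ preserves its maximal stable sets, and gives the bound for $(s,m)=(3,2)$. Every remaining case includes one of these two. ∎

### 5.6. Proof of Theorem 4.1

*The first statement.* Put $\kappa=c_3-c_2>0$, and let $d'=(d+1)4^d$, which bounds the degrees of $\Lambda(G)$. Choose positive integers $r$, $L_1$ and $L_2$, in that order, so that with $\omega=r\kappa$,
$$
\omega\ge2\varepsilon,\qquad L_1c_3\ge\kappa+\omega,\qquad c_1+L_1c_3d'+L_2c_2\le0,\qquad c_1+L_2c_3\ge\kappa+\omega .
$$
This is possible because $c_2<0<c_3$. Set $D=L_1d'+L_2$.

The wholes are the nodes $(v,\phi)$ of $\Lambda(G)$, grouped by $v$. Each whole has $L_2$ private parts. In addition, the two ends of each edge of $\Lambda(G)$ share $L_1$ parts that lie in no other whole. This system has pattern $G$ and the stated sizes. By Theorem 2.1, every set $J$ of wholes is the active set of an AH state.

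The degree of $(v,\phi)$ in $\Lambda(G)$ depends only on $v$. Call it $d_v$. Let $k_v$ be the least nonnegative integer for which
$$
\beta_v=c_1+L_1c_3d_v+L_2c_2+\kappa k_v\ge0 .
$$
The third displayed condition gives $\beta_v<\kappa$. The fourth then gives $k_v+r\le L_2$.

For $a\in\mathbb Z_4^E$, form a gene list $x(a)$ as follows. Report every shared part. Report $k_v+r$ private parts of $(v,\phi)$ if $(v,\phi)\in\Sigma_a$, and $k_v$ private parts otherwise. A part shared by $w$ and $w'$ has activity $Z_w+Z_{w'}-Z_wZ_{w'}$. So (2.2) becomes
$$
l_{x(a)}(J)=\sum_{(v,\phi)\in J}\beta_v+\omega\,|J\cap\Sigma_a|-L_1c_3\,e(J),
$$
where $e(J)$ is the number of edges of $\Lambda(G)$ inside $J$.

A whole contributes at most $\kappa+\omega\le L_1c_3$ to the first two terms. Removing from $J$ an end of an edge inside $J$ therefore cannot decrease the objective. The maximum is thus attained at a stable set, and by (5.10) it is at most
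$$
\ell=\sum_v\beta_v+\omega(n-1).
$$

If $\mathcal Q$ is $\varepsilon$-accurate, then each affine function $f_a=\ell+\varepsilon-l_{x(a)}$ is nonnegative on $\mathcal Q$. At the state with active set $J_b$, (5.10) shows that its value is
$$
\omega\{\operatorname{viol}(a,b)-1\}+\varepsilon=\omega M_\theta(a,b),\qquad\theta=\varepsilon/\omega\le\tfrac12 .
$$
By (5.9) and Theorem 4.2, every description of $\mathcal Q$ has size at least $e^{t/4800}-1$.

*The second statement.* We use the following result of Kolman and Koutecký (2015). Suppose that constraints are placed on $N$ binary variables, and that the graph joining variables that occur in a common constraint has treewidth $t'$. Then the convex hull of the solutions has a description of size $O(2^{t'}N)$.

Take a tree decomposition of the pattern of width $t$. Replace each node in each bag by the wholes of its group together with all their parts. The new bags have at most $q(D+1)(t+1)$ members.

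The groups of the wholes containing a given part form a clique of the pattern, so they occur together in some bag. It follows that the new bags containing that part form a subtree. It also follows that the variables of each equation in (2.1) lie in a common bag. Hence $t'<q(D+1)(t+1)$, and the bound follows. ∎
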